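\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}
\title[Stability of large Slezkin--Landau solutions]{Stability of large Slezkin--Landau solutions\\ to the Navier--Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

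\begin{abstract}
We show that the stationary jet driven by a point force in $\RR^3$ is asymptotically stable for every sufficiently large force. Under perturbations invariant under a nontrivial rotation about its axis, it is asymptotically stable for every force. In both cases, the linearized operator generates a bounded analytic semigroup on $L^2$. As an application, we construct solutions with large singularities moving along prescribed curves.
\end{abstract}
\maketitle

\section{Introduction}

A viscous incompressible fluid which fills $\RR^3$ and is pushed at one point by a constant force obeys the system
\begin{equation}\label{NS}
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=\kappa\delta_0e_1,\qquad \Div u=0 .
\end{equation}
For each $\kappa>0$ it has a stationary solution, found by Slezkin \cite{Sl} and Landau \cite{La}:
\begin{equation}\label{V}
V(x)=-2\nabla\log(c|x|-x_1)+\frac{2(c^2-1)\,x}{(c|x|-x_1)^2}.
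\end{equation}
Here $c\mapsto\kappa$ is a decreasing bijection of $(1,\infty)$ onto $(0,\infty)$, see \cite[Proposition 2.1]{CK}. As $\kappa\to\infty$, the flow concentrates into a thin jet along the positive $x_1$-axis. We prove that such jets are stable.

\begin{theorem}\label{T1}
There is $\kappa_0>0$ with the following property. Let $\kappa>0$, let $w_0\in L^3(\RR^3)$ be solenoidal, and assume that either
\begin{itemize}
\item $\kappa\ge\kappa_0$, or
\item $w_0$ is invariant under the rotation by $2\pi/N$ about the $x_1$-axis, for some $N\geq2$.
\end{itemize}
If $\|w_0\|_{L^3}\le\varepsilon(\kappa)$, then \eqref{NS} has a global solution with $u(0)=V+w_0$ such that
\[
\sup_{t>0}\|u(t)-V\|_{L^3}\le C(\kappa)\|w_0\|_{L^3}
\qquad\text{and}\qquad
\lim_{t\to\infty}\|u(t)-V\|_{L^3}=0 .
\]
\end{theorem}

One case is not settled here: perturbations containing the azimuthal modes $m=\pm1$, when $\kappa$ is neither small nor larger than $\kappa_0$. We have not computed $\kappa_0$.

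The stability of $V$ was proved in a space of pseudomeasures by Cannone and Karch \cite{CK}, for perturbations of finite energy in \cite{KP,KPS}, and in $L^3$ and Lorentz spaces in \cite{LZZ,BW}; see \cite{BP} for a recent account. All these results need $\kappa$ to be small. So do the construction of moving singularities by Karch and Zheng \cite{KZ}, which motivated this work, and the asymptotic expansions of stationary flows in \cite{KS,MT,JS}. The reason is that the terms $V\cdot\nabla w+w\cdot\nabla V$ have the same scaling as $\Delta w$, and are absorbed by it.

For large $\kappa$ one might expect instability. Round jets break down in experiments, and their parallel approximations have been studied for this reason since Batchelor and Gill \cite{BG}. This does not contradict Theorem \ref{T1}. Our constants depend on $\kappa$, so a disturbance may be strongly amplified before it decays.

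Our proof has two parts. By scaling, the spectral problem for the linearized operator reduces to a single value of the spectral parameter. The Mellin transform in $|x|$ turns it into a difference equation in a strip of the complex plane. We then construct a multiplier, holomorphic in the strip, which makes the stationary part of the equation positive on one edge and the spectral term nonnegative on the other. Cauchy's theorem excludes eigenfunctions.

The use of the Mellin transform goes back to Kondrat'ev \cite{Ko}, and equations on the sphere were used for this problem in \cite{Sv,JS}. That positivity trivializes a matrix boundary problem is a classical principle of Gohberg and Krein \cite{GK}. The auxiliary field $\xi$ in Section \ref{S5} involves a division by the speed of the jet, in the spirit of the quotient estimates of Guo and Iyer \cite{GI}.

\subsection*{Notation}
The subscript $\sigma$ marks spaces of solenoidal fields, and $\PP$ is the Leray projector. We use spherical coordinates $(r,\theta,\phi)$ with $x_1=r\cos\theta$. A field has \emph{mode} $m$ if its spherical components depend on $\phi$ through the factor $e^{im\phi}$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mathbb S^2)$, with the product antilinear in the second argument.

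\section{Main results}

By the Hardy inequality, the linearized operator
\[
Lw=-\Delta w+\PP\Div(V\otimes w+w\otimes V)
\]
is bounded from $\dot H^1_\sigma(\RR^3)$ to its dual. It preserves the modes.

\begin{theorem}\label{T2}
There is $\kappa_0>0$ such that the following holds for every $\kappa\ge\kappa_0$, and for every $\kappa>0$ on the subspace of fields without the modes $\pm1$.
\begin{enumerate}
\item[(i)] The operators $L:\dot H^1_\sigma\to(\dot H^1_\sigma)'$ and $L+\lambda:H^1_\sigma\to(H^1_\sigma)'$, where $\lambda\in\mathbb C\setminus(-\infty,0]$, are isomorphisms.
\item[(ii)] The operator $-L$ generates a bounded analytic semigroup on $L^2_\sigma$. For $2\le q\le6$ and $t>0$,
\begin{equation}\label{semi}
\|e^{-tL}\PP(f+\Div\FF)\|_{L^q}\le Ct^{-\frac34+\frac3{2q}}\big(\|f\|_{L^2}+t^{-\frac12}\|\FF\|_{L^2}\big).
\end{equation}
\end{enumerate}
\end{theorem}

Theorem \ref{T1} is a special case of a result for a moving force:
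\begin{equation}\label{SNS}
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=\kappa\delta_{\gamma(t)}e_1,\qquad\Div u=0,\qquad u(0)=V+w_0.
\end{equation}

\begin{theorem}\label{T3}
Let $0<T\le\infty$, let $\gamma:[0,T)\to\RR^3$ be locally absolutely continuous with $\gamma(0)=0$, and let $w_0\in L^{3,\infty}(\RR^3)$ be solenoidal. Assume either that $\kappa\ge\kappa_0$, or that $\gamma$ lies on the $x_1$-axis and $w_0$ has the symmetry from Theorem \ref{T1}. There is $\varepsilon=\varepsilon(\kappa)>0$ such that, if
\[
\delta:=\|w_0\|_{L^{3,\infty}}+\operatorname*{ess\,sup}_{0<t<T}t^{1/2}|\gamma'(t)|\le\varepsilon,
\]
then \eqref{SNS} has a distributional solution $u\in L^\infty(0,T;L^{3,\infty})$ with the following properties.
\begin{enumerate}
\item[(i)] $\|u(t)-V(\cdot-\gamma(t))\|_{L^q}\le C(\kappa,q)\,\delta\, t^{-\frac12+\frac3{2q}}$ for $3<q<6$.
\item[(ii)] For $t>0$, the field $u$ is smooth in $x$ away from $x=\gamma(t)$.
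\item[(iii)] If $\gamma=0$, $T=\infty$ and $w_0\in L^3$, the conclusions of Theorem \ref{T1} hold.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $V\notin L^q_{\rm loc}$ for $q\geq3$, property (i) shows that $u$ is singular at every point of the curve, with leading term $V(x-\gamma(t))$. For $w_0=0$, the smallness condition holds for every Lipschitz curve on a short time interval. In \cite{KZ}, H\"older curves are allowed for all times, but the force has to be small.
\end{remark}

Section \ref{S3} reduces Theorem \ref{T2} to two inequalities on the sphere. We prove them first for axisymmetric fields, in Section \ref{S4}, where the method is easiest to see. Section \ref{S5} treats the other modes, and Section \ref{S6} completes the proofs.

\section{Estimates on the sphere}\label{S3}

\subsection{The linearized operator}
Put
\[
a=\frac c{\sqrt{c^2-1}},\qquad b=\frac1{\sqrt{c^2-1}},\qquad \ell=a|x|-bx_1,
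\]
so that $a^2-b^2=1$. Then $V=-2\nabla\log\ell+2\ell^{-2}x$ and $\curl V=2\nabla\ell^{-2}\times x$. For solenoidal $w$ we have
\[
V\cdot\nabla w+w\cdot\nabla V=\curl w\times V+\curl V\times w+\nabla(V\cdot w).
\]
Together with $x\times\curl w=\nabla(x\cdot w)-x\cdot\nabla w-w$, this shows that $-\Delta w+V\cdot\nabla w+w\cdot\nabla V$ differs by $-2\nabla(w\cdot\nabla\log\ell)$ from the value at $\tau=1$ of
\begin{equation}\label{Ltau}
\ell^{-2}\Big[\curl(\ell^2\curl w)+\tau\big(2x\cdot\nabla w+2w-4(w\cdot\nabla\log\ell)\,x\big)\Big].
\end{equation}
The parameter $\tau\in[0,1]$ will be needed only to compute an index.

From now on, differential operators applied to objects on $\mathbb S^2$ are those of the sphere, and $Jv=e_r\times v$. Thus $\curl v=-\Div Jv$. We set
\[
K=\ell/r=a-b\cos\theta,\qquad k=K^2,\qquad G=|\nabla K|^2=b^2\sin^2\theta=2aK-k-1 .
\]
The Hessian of $K$ is $a-K$ times the metric, and
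\[
K\Delta K=G+1-k,\qquad \Delta\log K=k^{-1}-1,\qquad (2a)^{-1}\le K\le2a .
\]
We write a field $he_r+v$ on the sphere, with $v$ tangent, as $w=(h,v)$. With it we associate
\[
D=\Div v,\quad\zeta=\curl v,\quad y=k\zeta,\quad\mu=v\cdot\nabla K,\quad\nu=v\cdot J\nabla K,\quad B=sv-\nabla h,
\]
where $s\in\mathbb C$. Note that $|\mu|^2+|\nu|^2=G|v|^2$.

The homogeneous field $r^{s-1}w$ is solenoidal when $w$ belongs to
\[
\cS_s=\{(h,v)\text{ smooth}:\ (s+1)h+D=0\},
\]
and its curl is $r^{s-2}(\zeta,JB)$. Hence \eqref{Ltau} maps $r^{s-1}w$ to $r^{s-3}k^{-1}A^\tau_sw$, where
\begin{equation}\label{A}
\begin{split}
A^\tau_sw&=Z+\tau\big(2sw-(4h+4\mu/K,\,0)\big),\\
Z&=\big(\Div(kB),\,-(s+1)kB-J\nabla y\big).
\end{split}
\end{equation}
We abbreviate $A_s=A_s^1$. The gradient of $r^{s-2}g$ is $r^{s-3}\nabla_sg$, where $\nabla_sg=((s-2)g,\nabla g)$. If $\re s=\frac12$, a smooth field is orthogonal to $\cS_s$ exactly when it has the form $\nabla_sg$. Finally, put $M=(s+1)(2-s)$. For $s=\frac12+i\sigma$,
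\begin{equation}\label{M}
M=|s+1|^2=\tfrac94+\sigma^2,\qquad -s(s+1)=M-3-2i\sigma .
\end{equation}

\subsection{Auxiliary estimates}
For $e\in\RR$, let
\[
U_e=2k-(2e+1)(1-k)-(e^2+3e+1)G .
\]

\begin{lemma}\label{hardy}
Let $g$ be a smooth function of mode $m\neq0$. Then $\int k|\nabla g|^2\ge\int U|g|^2$ for
\[
U=U_e\qquad\text{and for}\qquad U=\frac{10K^eU_e+K^{e'}U_{e'}}{10K^e+K^{e'}}\qquad(e,e'\in\RR).
\]
If $|m|\ge2$, one may also take $U=4+2k+2G$. Moreover,
\begin{equation}\label{sector}
\int|\nabla g|^2\ge\int(1+k^{-1})|g|^2+\Big|\im\int\bar g\,\nabla g\cdot\nabla\log K\Big| .
\end{equation}
\end{lemma}

\begin{proof}
Let $1\le j\le|m|$, let $f$ be $\sin^j\theta$ times a positive smooth function of $K$, and let $\varrho=\varrho(K)>0$. Integration by parts gives
\[
\int\varrho|\nabla g|^2\ge\int\varrho\,|\partial_\theta g-g\,\partial_\theta\log f|^2-\int\frac{\Div(\varrho\nabla(fe^{ij\phi}))}{fe^{ij\phi}}|g|^2 .
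\]
For $\varrho=k$ and $f=K^e\sin^j\theta$, the coefficient of $|g|^2$ in the last term, with its sign, is
\[
j(j+1)k-\big((j+1)e+j\big)(G+1-k)-e(e+1)G .
\]
The three choices of $U$ come from $j=1$, from $f=(10K^e+K^{e'})\sin\theta$, and from $j=2$, $e=-2$. For $\varrho=1$ and $f=K^{-1/2}\sin\theta$, the coefficient is $1+k^{-1}+G/(4k)$. Now \eqref{sector} follows from
\[
|\im\bar g\,\partial_\theta g|\,\frac{\sqrt G}K\le|\partial_\theta g-g\,\partial_\theta\log f|^2+\frac G{4k}|g|^2 .\qedhere
\]
\end{proof}

\begin{lemma}
For a smooth tangent field $v$, a smooth real function $\varphi$, and $e\in\RR$,
\begin{gather}
\re\int\varphi(K)(D\bar\mu-\zeta\bar\nu)=-\frac12\int\varphi'(K)(|\mu|^2-|\nu|^2),\label{poh}\\
\Delta\mu=\Div(D\nabla K)+J\nabla\zeta\cdot\nabla K,\qquad
\Delta\nu=\Div(\zeta\nabla K)-J\nabla D\cdot\nabla K,\label{lap}\\
\int|KD+e\mu|^2+|K\zeta+e\nu|^2\ge\int(2ek+2-2e)|v|^2 .\label{boch}
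\end{gather}
If $v$ has mode $m\ne0$, then
\begin{equation}\label{GY}
\int G(|D|^2+|\zeta|^2)\ge\max\Big\{m^2b^2\|v\|^2,\ 2\int G|v|^2\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
The traceless tensor $\re v\otimes\bar v-\frac12|v|^2I$ has divergence $\re(D\bar v+\zeta J\bar v)$. Testing it with $\varphi(K)\nabla K$ gives \eqref{poh}.

Since the Hessian of $K$ is a multiple of the metric,
\[
\nabla\mu-J\nabla\nu=D\nabla K-\zeta J\nabla K .
\]
The divergence and the curl of this identity give \eqref{lap}. Its $L^2$-norm gives
\[
\int G(|D|^2+|\zeta|^2)=\|\nabla\mu\|^2+\|\nabla\nu\|^2 .
\]
The angular derivatives alone yield the first bound in \eqref{GY}, and the Poincar\'e inequality yields the second.

Finally, dividing the metric by a function $\varrho>0$ produces the curvature $\varrho(1+\frac12\Delta\log\varrho)$. Bochner's inequality for a one-form $X$ in the new metric reads
\[
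\int\varrho\,(|\Div X|^2+|\curl X|^2)\ge\int\varrho\,(2+\Delta\log\varrho)|X|^2 .
\]
Take $\varrho=K^{2-2e}$ and $X=K^ev$ to obtain \eqref{boch}.
\end{proof}

\subsection{The Mellin transform}
For a field $w$ on $\RR^3$, let $w_s=\int_0^\infty r^{-s}w(r\,\cdot)\,dr$. Then
\[
\int_{\RR^3}|x|^{-2\beta-1}|w|^2dx=\frac1{2\pi}\int_\RR\|w_{\beta+i\sigma}\|^2d\sigma .
\]
Consider an operator $\cM=-\Delta+b_1\nabla+b_0$ which commutes with rotations about the axis. Its matrix coefficients $b_1$ and $b_0$ are smooth for $x\ne0$ and homogeneous of degrees $-1$ and $-2$. We call $\cM$ \emph{nondegenerate} in mode $m$ if, for $\re s=\frac12$, no nonzero $w\in\cS_s$ of mode $m$ solves $\cM(r^{s-1}w)+r^{s-3}\nabla_sg=0$ with some $g$.

\begin{lemma}\label{fred}
Restrict all spaces to a set of modes in which $\cM$ is nondegenerate. Then $\PP\cM:\dot H^1_\sigma\to(\dot H^1_\sigma)'$ is an isomorphism. For $\lambda\notin(-\infty,0]$, the operator $\PP\cM+\lambda:H^1_\sigma\to(H^1_\sigma)'$ has closed range and finite-dimensional kernel.
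\end{lemma}

\begin{proof}
On the line $\re s=\frac12$, the Mellin transform identifies $\dot H^1_\sigma$ with the direct integral of spaces $H_s$. Here $H_s$ is the completion of $\cS_s$ in the norm $(\|\nabla w\|^2+|s-1|^2\|w\|^2)^{1/2}$, computed in Cartesian components. The form of $\cM$ becomes the direct integral of operators $I+T_s$ with
\[
|(T_sw,\varphi)_{H_s}|\le C\|w\|_{H_s}\|\varphi\| .
\]
So $T_s$ is compact and has norm $O(|s|^{-1})$. It is continuous in $s$ when we parametrize $H_s$ by $v$.

If $(I+T_s)w=0$, then $r^{s-1}w$ solves a perturbed Stokes system weakly in $\RR^3\setminus\{0\}$. It is therefore smooth, and it vanishes by nondegeneracy. Hence the inverses $(I+T_s)^{-1}$ exist and are uniformly bounded. This proves the first claim.

For the second, let $w_n\rightharpoonup0$ in $H^1_\sigma$ and $(\PP\cM+\lambda)w_n\to0$. We have to show that $w_n\to0$ in $H^1$. Test with $\varphi_n=(\bar\lambda-\Delta)^{-1}w_n$. Since $\varphi_n\rightharpoonup0$ in $H^2$, we have $\varphi_n/|x|\to0$ in $L^2$. It follows that $w_n\to0$ in $L^2$, and hence in $L^4$.

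Now let $\varphi$ range over the unit ball of $\dot H^1_\sigma$. Then $\varphi-e^\Delta\varphi$ is bounded in $H^1$, and $\cM^*e^\Delta\varphi$ is bounded in $L^2+L^{4/3}$. Thus $\PP\cM w_n\to0$ in $(\dot H^1_\sigma)'$, and the first claim gives $\nabla w_n\to0$ in $L^2$.
\end{proof}

By a \emph{multiplier} we mean a family of linear maps $\Xi_s:\cS_s\to k^{-1}\cS_s$, defined for $|\re s|\le\frac12$. We require that, as maps of $v\in H^j(\mathbb S^2)$ into $L^2(\mathbb S^2)$ for some $j$, they are holomorphic and polynomially bounded in $s$. By a \emph{weight} we mean a function $F$ which is holomorphic near the strip $\frac12\le\re s\le\frac32$ and decays exponentially in it.

\begin{proposition}\label{crit}
Fix a mode $m$. Suppose that, on fields of this mode, a multiplier and a weight satisfy
\begin{align}
\re\big[F(s)\langle A_sw,\Xi_sw\rangle\big]&>0&&\text{for }\re s=\tfrac12,\quad 0\ne w\in\cS_s,\label{I}\\
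\re\big[F(z+2)\langle kw,\Xi_zw\rangle\big]&\ge0&&\text{for }\re z=-\tfrac12,\quad w\in\cS_z.\label{II}
\end{align}
Then, in mode $m$, the operator \eqref{Ltau} with $\tau=1$ is nondegenerate and $L+1$ is injective on $H^1_\sigma$.
\end{proposition}

\begin{proof}
Nondegeneracy follows from \eqref{I}, because $k\nabla_sg$ is orthogonal to $\Xi_sw$.

Let $w\in H^1_\sigma$ have mode $m$ and solve $(L+1)w=0$. Then
\[
w=-(1-\Delta)^{-1}\PP\Div(V\otimes w+w\otimes V).
\]
The operator $(1-\Delta)^{-1}\PP\Div$ commutes with all rotations. Both it and its gradient are Mikhlin multipliers. They are thus bounded on $X=L^2((1+|x|^2)dx)$, since this weight is in the class $A_2$; see \cite[Chapter V]{St}. By the Hardy inequality $V\otimes w\in X$, so $w,\nabla w\in X$.

Let $\Omega^j$ stand for products of $j$ Lie derivatives along rotation fields. We have
\[
|\Omega^{j+1}(V\otimes w)|\le C\sum_{i\le j}\big(|\nabla\Omega^iw|+|x|^{-1}|\Omega^iw|\big).
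\]
Induction gives $\Omega^jw,\nabla\Omega^jw\in X$ for all $j$. Consequently, $s\mapsto w_s$ belongs to the Hardy class $H^2$ of the strip $-\frac32<\re s<\frac12$, with values in every Sobolev space on $\mathbb S^2$. Moreover, $w_s\in\cS_s$.

The Mellin transform of $|x|^2w$ is $w_{s-2}$. So the equation says that, for almost every $s$ with $\re s=\frac12$, the field $A_sw_s+kw_{s-2}$ is orthogonal to $k^{-1}\cS_s$. The function
\[
\Phi(s)=F(s)\,\langle kw_{s-2},\,\Xi_{1-\bar s}\,w_{1-\bar s}\rangle
\]
is holomorphic in $\frac12<\re s<\frac32$ and belongs to the Hardy class $H^1$ there. Its integrals over the two edges are therefore equal. On the right edge $1-\bar s=s-2$, and $\re\Phi\ge0$ by \eqref{II}. On the left edge $1-\bar s=s$, and $\Phi=-F\langle A_sw_s,\Xi_sw_s\rangle$. By \eqref{I}, $w_s=0$ almost everywhere on the left edge. Hence $w=0$.
\end{proof}

\section{Axisymmetric perturbations}\label{S4}

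\begin{theorem}\label{axi}
For every $c>1$, the assumptions of Proposition \ref{crit} hold in mode $m=0$.
\end{theorem}

\begin{proof}
We use $K\in[a-b,a+b]$ as the variable, and a prime denotes $d/dK$. The area element is a constant multiple of $dK$. We have $D=\mu'$ and $\zeta=\nu'$, and $\mu,\nu$ vanish at both ends. For such functions, the substitution $\mu=GK^e\tilde\mu$ and the identity $KG'=G+1-k$ give the Hardy inequality
\begin{equation}\label{h1}
\int K^j|\mu'|^2\ge\int K^{j-2}\Big[\frac{(j+2e+2)k-j-2e}G-(e+1)(j+e)\Big]|\mu|^2 .
\end{equation}
We choose the weight
\[
F(s)=\Gamma\Big(\frac{s+3}2\Big)\Gamma\Big(\frac{6-s}2\Big).
\]
It is positive for $\re s=\frac32$. At $s=\frac12+i\sigma$ it is a positive multiple of $4-s$, hence of $1-\frac27i\sigma$. The operator $A_s$ preserves the two mutually orthogonal classes $\{\mu=0\}$ and $\{\nu=0\}$, so we treat them separately.

\emph{Step 1: Pure swirl.} If $\mu=0$, put $\Xi_sw=w$. Then \eqref{II} is clear, and
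\[
\re\big[(1-\tfrac27i\sigma)\langle A_sw,w\rangle\big]=\int k|\nu'|^2+\Big(1+\tfrac47\sigma^2+\big(\tfrac37\sigma^2-\tfrac34\big)k\Big)\frac{|\nu|^2}G .
\]
This is positive by \eqref{h1} with $j=2$, $e=-1$.

\emph{Step 2: No swirl.} If $\nu=0$, put
\[
\Xi_sw=k^{-1}\Big(-\frac{(K\mu)'}{s+1},\ Kv\Big).
\]
Since $\re\int\mu'\bar\mu=0$, we have $\re\langle kw,\Xi_zw\rangle=\int K|w|^2$. This gives \eqref{II}. To prove \eqref{I}, set
\begin{gather*}
\mathsf A_1=\int KG|\mu''|^2,\qquad \mathsf A_2=\int\frac GK|\mu'|^2,\qquad \mathsf B_\pm=\int K^{\pm1}|\mu'|^2,\\
\mathsf C_\pm=\int K^{-2\pm1}|\mu|^2,\qquad \mathsf I_\pm=\im\int K^{-1\pm1}\mu'\bar\mu,\qquad \mathsf V_j=\int\frac{K^j}G|\mu|^2 .
\end{gather*}
By \eqref{A}, the radial component of $-(s+1)A_sw$ is
\[
-(kG\mu'')'+(s+1)(2-sk)(\mu'+2\mu/K)-6\mu' .
\]
The tangent component of $A_sw$ is $-k\nabla D+s(2-(s+1)k)v$. Integrating by parts, we get for $\re s=\frac12$
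\begin{align*}
M\langle A_sw,\Xi_sw\rangle={}&\mathsf A_1+2\mathsf A_2+2\mathsf C_-+2i(\mathsf I_--\mathsf I_+)-6(\mathsf B_-+\mathsf C_-+i\mathsf I_-)\\
&+2(s+1)(\mathsf B_-+5\mathsf C_--i\mathsf I_-)-s(s+1)(\mathsf B_++2\mathsf C_+-i\mathsf I_+)\\
&+M\big(\mathsf B_++i\mathsf I_+-s(s+1)\mathsf V_1+2s\mathsf V_{-1}\big).
\end{align*}
Multiply by $1-\frac27i\sigma$ and take the real part. The terms with $\mathsf I_-$ cancel, and we obtain
\begin{align*}
&\mathsf A_1+2\mathsf A_2-3\mathsf B_-+11\mathsf C_-+M\mathsf V_{-1}+\tfrac47\sigma^2(\mathsf B_-+5\mathsf C_-+M\mathsf V_{-1})\\
&\quad+\big(\tfrac32+\tfrac{10}7\sigma^2\big)\mathsf B_++\big(\tfrac67\sigma^2-\tfrac32\big)\mathsf C_+-\tfrac{12}7\sigma\mathsf I_++M\big(\tfrac37\sigma^2-\tfrac34\big)\mathsf V_1 .
\end{align*}
Since $\frac{12}7|\sigma\mathsf I_+|\le\frac{10}7\sigma^2\mathsf B_++\frac58\mathsf C_+$, this expression is at least
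\[
\mathsf Q=\mathsf A_1+2\mathsf A_2-3\mathsf B_-+11\mathsf C_-+\tfrac32\mathsf B_+-\tfrac{17}8\mathsf C_+-\tfrac{27}{16}\mathsf V_1+\tfrac94\mathsf V_{-1}.
\]

\emph{Step 3: Positivity of $\mathsf Q$.} We use four inequalities:
\begin{align*}
\mathsf A_1&\ge4\mathsf B_--6\mathsf C_--\tfrac14(9\mathsf V_{-3}+6\mathsf V_{-1}+\mathsf V_1),&
\mathsf B_+&\ge2\mathsf V_1-\tfrac14\mathsf C_+,\\
\mathsf A_2&\ge\tfrac3{16}\int GK^{-3}|\mu|^2+\tfrac34(\mathsf C_+-\mathsf C_-),&
\mathsf B_-&\ge\tfrac52\mathsf V_{-3}-\tfrac12\mathsf V_{-1}.
\end{align*}
The bound for $\mathsf A_1$ is the expansion of
\[
\int KG\Big|\mu''+\frac{\mu'}K+\frac{(3+k)\mu}{2kG}\Big|^2\ge0 .
\]
The bound for $\mathsf A_2$ follows from the substitution $\mu=K^{3/4}\tilde\mu$. The other two follow from \eqref{h1} with $(j,e)=(1,-\frac12)$ and $(-1,-\frac34)$. Inserting them and dropping nonnegative terms, we find
\[
\mathsf Q\ge\int\Big(\frac38\,\frac Gk+\frac{17}{16}\,\frac kG-1\Big)\frac{|\mu|^2}K\ge\frac14\mathsf C_+ .
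\]
This proves \eqref{I}.
\end{proof}

\section{Nonaxisymmetric perturbations}\label{S5}

In this section all fields have a fixed mode $m\ne0$.

\subsection{The multiplier}
Let $|\re s|\le\frac12$, so that $\re M\ge\frac54$. Given a field $X=(X_r,X')$, there is a unique solution $g$ of
\[
-\Div(k^2\nabla g)+Mk^2g=-(s+1)kX_r-\Div(kX').
\]
Then $\Pi_sX:=X-k\nabla_sg$ lies in $k^{-1}\cS_s$. The map $\Pi_s$ is holomorphic and polynomially bounded in $s$. For $\re s=\frac12$ it is the orthogonal projection onto $k^{-1}\cS_s$.

Next, let $RX=k\curl(X'/k)$. Its adjoint is $R^*g=(0,-k^{-1}J\nabla(kg))$, which also lies in $k^{-1}\cS_s$. For $w\in\cS_s$ and $Z$ from \eqref{A}, put $Y=RZ+2\zeta$. Explicitly,
\begin{equation}\label{Y}
\begin{split}
Y&=-\Div(k\nabla\zeta)+(2-s(s+1))k\zeta\\
&=-\Delta y+2\nabla\log K\cdot\nabla y+(2k^{-1}-s(s+1))y .
\end{split}
\end{equation}
We define
\begin{equation}\label{Xi}
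\Xi_sw=\frac{s+1}2\,\Pi_sZ+\frac{R^*Y}{2(1-s)},\qquad F(s)=\sqrt{\Gamma(s+1)\Gamma(2-s)},
\end{equation}
where the root is positive on the real axis. Note that $F>0$ for $\re s=\frac12$.

\subsection{The spectral term}

\begin{lemma}\label{right}
For every $c>1$ and $m\neq0$, the pair \eqref{Xi} satisfies \eqref{II}.
\end{lemma}

\begin{proof}
Let $z=-\frac12+i\sigma$, $\beta_1=\langle kw,\Pi_zZ\rangle$ and $\beta_2=\langle y,Y\rangle$. We have
\[
2\langle kw,\Xi_zw\rangle=\frac{|z|^2\beta_1}{z+1}+\frac{\beta_2}{z+2},\qquad F(z+2)=|\Gamma(z+1)|\sqrt{(z+1)(z+2)} .
\]
The product of these is a positive multiple of
\[
e^{-i\psi}|z||z+2|\,\beta_1+e^{i\psi}\beta_2,\qquad\psi=\tfrac12\arg\frac{z+1}{z+2}.
\]
Here $|\psi|\le\pi/12$, so $|\tan\psi|\le\frac13$. Also $|z||z+2|\le|z|^2+1$. It therefore suffices to prove
\begin{equation}\label{betas}
\re\beta_1-\tfrac13|\im\beta_1|\ge-\|y\|^2,\qquad\re\beta_2-\tfrac13|\im\beta_2|\ge(|z|^2+1)\|y\|^2 .
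\end{equation}
By \eqref{Y},
\[
\re\beta_2=\int|\nabla y|^2+(1+k^{-1}+|z|^2)|y|^2,\qquad|\im\beta_2|=2\Big|\im\int\bar y\nabla y\cdot\nabla\log K\Big| .
\]
So the second inequality in \eqref{betas} follows from \eqref{sector}.

For the first, observe that $\cS_z$ is orthogonal to all fields $(z\varphi,\nabla\varphi)$. Adding such a field to $w$ changes neither $B$ nor $\zeta$. Since $\re z(z+3)=-\frac54-\sigma^2<0$, we can choose $\varphi$ so that $(H,W)=k(h+z\varphi,v+\nabla\varphi)$ satisfies
\[
\Div(kW)+(z+3)kH=0 .
\]
Then $(H,W)$ is orthogonal to all fields $k\nabla_zg$, and so $\beta_1=\langle(H,W),Z\rangle$. With $P=2W\cdot\nabla\log K$ and $Q=2W\cdot J\nabla\log K$, we have
\[
\Div W=-P-(z+3)H,\qquad\curl W=y+Q,\qquad kB=zW-\nabla H+2H\nabla\log K .
\]
Integration by parts gives
\[
\beta_1=\int|zW-\nabla H|^2+zP\bar H-2\bar H\nabla H\cdot\nabla\log K+(y+Q)\bar y .
\]
Identity \eqref{poh} for the field $W$ and the function $2/K$ reads
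\[
\re\int y\bar Q+\tfrac54|P|^2+\tfrac34|Q|^2+(z+3)H\bar P=0 .
\]
We expand the square in $\beta_1$ and add this identity:
\begin{align*}
\re\beta_1=\int&|\nabla H|^2+|z|^2|W|^2+\big(k^{-1}+\tfrac32+2\sigma^2\big)|H|^2+\re\big[(3+2i\sigma)H\bar P\big]\\
&+\tfrac54|P|^2+|y|^2+2\re y\bar Q+\tfrac34|Q|^2 .
\end{align*}
Apply \eqref{sector} to $H$ and use $|z|\le\frac12|3+2i\sigma|$. Then $\re\beta_1-\frac13|\im\beta_1|$ is at least
\[
\int\Big[\big(\tfrac52+2\sigma^2\big)|H|^2-\tfrac76|3+2i\sigma||H||P|+\tfrac54|P|^2\Big]+\Big[|y|^2-\tfrac73|y||Q|+\tfrac34|Q|^2\Big].
\]
The first bracket is nonnegative, because $\frac{49}{36}(9+4\sigma^2)\le\frac{25}2+10\sigma^2$. The second is at least $-\frac{22}{27}|y|^2$.
\end{proof}

\subsection{The stationary part}

\begin{theorem}\label{left}
There is $a_0$ with the following property. Suppose that $|m|\ge2$, or that $|m|=1$ and $a\ge a_0$. Then $\re\langle A^\tau_sw,\Xi_sw\rangle>0$ for $\re s=\frac12$, $0<\tau\le1$ and $0\ne w\in\cS_s$.
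\end{theorem}

\begin{proof}
Let $s=\frac12+i\sigma$ and $S=\tau^{-1}\re\langle A^\tau_sw,\Xi_sw\rangle$. Put
\[
\Theta=D+\frac{2\mu}K,\qquad\Sigma=\zeta-\frac{2\nu}K,\qquad\xi=\Big(-\frac\Theta{s+1},\,v\Big).
\]
Since $k\Theta=\Div(kv)$, we have $\xi\in k^{-1}\cS_s$.

\emph{Step 1: Removing the projection.} By \eqref{A},
\[
A^\tau_sw=Z+\tau\big(2(s+1)\xi-(6h,2v)\big),\qquad RA^\tau_sw=Y-2\zeta+2\tau s\Sigma .
\]
We use $\langle Z,\Pi_sZ\rangle=\|\Pi_sZ\|^2$, $\langle\xi,\Pi_sZ\rangle=\langle\xi,Z\rangle$, and
\[
\tfrac34\|\Pi_sZ\|^2-\tfrac12\sqrt M\,\|(6h,2v)\|\,\|\Pi_sZ\|\ge-3\|D\|^2-\tfrac M3\|v\|^2 .
\]
This gives $S\ge\cG+\tau^{-1}\mathcal T-\frac M3\|v\|^2$, where
\[
\cG=M\re\langle Z,\xi\rangle+\re\langle Y,\Sigma\rangle-3\|D\|^2,\qquad\mathcal T=\re\frac{\langle Y-2\zeta,Y\rangle}{2s}.
\]

We claim that $\mathcal T\ge0$. We may assume that $\|\zeta\|=1$. Put $\rho=\re\langle Y,\zeta\rangle$ and $X=\sigma^2\int k|\zeta|^2$. By \eqref{Y} and Lemma \ref{hardy} with $U_{-17/8}$, we have $\|Y\|\ge\rho\ge\frac{13}4+X$. Therefore
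\[
4|s|^2\mathcal T=\|Y\|^2-2\rho-8X\ge\big(\tfrac{13}4+X\big)\big(\tfrac54+X\big)-8X>0 .
\]
Consequently,
\begin{equation}\label{S}
S\ge\cG+\mathcal T-\tfrac M3\|v\|^2,\qquad\mathcal T\ge0 .
\end{equation}

\emph{Step 2: An identity for $\cG$.} Since $(s+1)B=\nabla D+s(s+1)v$,
\begin{align*}
M\langle Z,\xi\rangle&=\int k\nabla D\cdot\nabla\bar\Theta-s(s+1)k(|\Theta|^2+M|v|^2)+Mk(D\bar\Theta+|\zeta|^2),\\
\langle Y,\Sigma\rangle&=\int k\nabla\zeta\cdot\nabla\bar\Sigma+(2-s(s+1))k\zeta\bar\Sigma .
\end{align*}
We have $\Div(k\nabla(\mu/K))=K\Delta\mu-\mu\Delta K$ and $2\re\int K\bar D\Div(D\nabla K)=\int(1-k)|D|^2$, and likewise for $\nu$ and $\zeta$. Hence \eqref{lap} gives
\begin{align*}
2\re\int k\nabla D\cdot\nabla\frac{\bar\mu}K&=\re\int-(1-k)|D|^2-2K\bar D\,J\nabla\zeta\cdot\nabla K+2\Delta K\,D\bar\mu,\\
-2\re\int k\nabla\zeta\cdot\nabla\frac{\bar\nu}K&=\re\int(1-k)|\zeta|^2-2K\bar\zeta\,J\nabla D\cdot\nabla K-2\Delta K\,\zeta\bar\nu .
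\end{align*}
The key point is the cancellation in the sum of these two lines. The middle terms add up to $-\int J\nabla\re(\bar D\zeta)\cdot\nabla k=0$. By \eqref{poh} with $\varphi=2(a-K)$, the last terms add up to $2\int(|\mu|^2-|\nu|^2)$.

We expand the remaining terms using \eqref{M}. We then remove $(6M-12)K\re D\bar\mu$ by \eqref{poh} with $\varphi=K$. The result is
\begin{equation}\label{G}
\begin{split}
\cG=\int&k(|\nabla D|^2+|\nabla\zeta|^2)-4|D|^2+|\zeta|^2+(2M-2)k(|D|^2+|\zeta|^2)\\
&+(M-4)|\mu|^2+(3M-8)|\nu|^2+M(M-3)k|v|^2\\
&+2K\re\big[(2M-5+2i\sigma)\zeta\bar\nu\big].
\end{split}
\end{equation}

\emph{Step 3: The case $|m|\ge2$ or $M\ge4$.} Since $|2M-5+2i\sigma|=2M-4$, the last term in \eqref{G} is at least $-(2M-4)(k|\zeta|^2+|\nu|^2)$. Thus $S\ge S_1+\int n|v|^2$, where
\begin{align*}
S_1&=\int k(|\nabla D|^2+|\nabla\zeta|^2)+\big((2M-2)k-4\big)|D|^2+2k|\zeta|^2,\\
n&=(M-4)G+M(M-3)k-M/3 .
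\end{align*}
To bound $n$ from below, note that
\[
M(M-3)=\sigma^4+\tfrac32\sigma^2-\tfrac{27}{16},\qquad\sigma^4k-\tfrac13\sigma^2\ge-\tfrac1{36k}\ge-\tfrac19a^2 .
\]

If $|m|\ge2$, we use Lemma \ref{hardy}, then \eqref{GY}, and \eqref{boch} with $e=0$:
\[
S_1\ge\int(2G+4k)(|D|^2+|\zeta|^2)\ge8a^2\|v\|^2 .
\]
Since $G+k\le4a^2-1$, we have $n\ge-\frac74(G+k)-\frac34-\frac19a^2>-8a^2$. So $S>0$.

If $|m|=1$ and $M\ge4$, we use $U_{-5/2}$ for $D$ and $U_{-1/2}$ for $\zeta$:
\[
S_1\ge\int\big(\tfrac14G+4k\big)(|D|^2+|\zeta|^2)\ge\big(\tfrac14b^2+8\big)\|v\|^2 .
\]
Here $n\ge-\frac34-\frac19a^2$, and again $S>0$.

\emph{Step 4: The case $|m|=1$ and $M\le4$.} Only this step needs $a$ to be large. Below, $o(1)$ refers to $a\to\infty$ and is uniform in $s$ and $w$.

By \eqref{Y} and the Poincar\'e inequality, $\re\langle Y,y\rangle\ge2\|y\|^2$. Since $|s|^2\le2$,
\[
\mathcal T\ge\frac{\|Y\|^2}{8|s|^2}-2\|\zeta\|^2\ge\tfrac14\|y\|^2-2\|\zeta\|^2 .
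\]
Apply Lemma \ref{hardy} to $\zeta$ with $U_{-3/2}$, and to $D$ with the mean for $e=-\frac{13}5$, $e'=-\frac32$. Then \eqref{S} and \eqref{G} give
\begin{equation}\label{S4b}
S\ge\cE-\cN(v)-8\int K|\zeta||\nu|-\tfrac43\|v\|^2,
\end{equation}
where
\begin{gather*}
\cE=\int W_1|D|^2+W_2|\zeta|^2,\qquad\cN(v)=\int\tfrac74|\mu|^2+\tfrac54|\nu|^2+\tfrac{27}{16}k|v|^2,\\
W_0=\tfrac54G+\tfrac52k,\qquad W_1=\frac{2+3k+\frac25G+K^{11/10}(W_0-2)}{10+K^{11/10}},\qquad W_2=2aK+\tfrac14k^2 .
\end{gather*}
Both $W_1$ and $W_2$ are at least $G/25$. So \eqref{GY} gives
\begin{equation}\label{vE}
\|\nu\|^2\le b^2\|v\|^2\le25\,\cE .
\end{equation}
Also $W_2/k\to\infty$ uniformly on the sphere. Hence the last two terms in \eqref{S4b} are $o(1)\cE$.

It remains to estimate $\cN(v)$. Take $e=\frac7{20}$ in \eqref{boch} and use \eqref{poh} with $\varphi=K$:
\[
\int k(|D|^2+|\zeta|^2)+4eK\re\zeta\bar\nu\ge\int(e-e^2)|\mu|^2-(e+e^2)|\nu|^2+2ek|v|^2 .
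\]
Add $\frac52$ times this inequality to $\frac54$ times the second bound in \eqref{GY}. On the right, $|\mu|^2$, $|\nu|^2$ and $k|v|^2$ get the coefficients $\frac{491}{160}$, $\frac{211}{160}$ and $\frac74$. Each exceeds $1.03$ times its coefficient in $\cN$. Absorbing the term with $\zeta\bar\nu$, we obtain
\begin{equation}\label{out}
1.03\,\cN(v)\le\int W_0|D|^2+C\int(G+k)|\zeta|^2
\end{equation}
for every tangent field of mode $\pm1$, with an absolute constant $C$.

Fix a small $\epsilon>0$. Choose a smooth $\chi(\theta)\in[0,1]$ which vanishes near $\theta=0$, equals $1$ for $\theta\ge\epsilon$, and satisfies $|\theta\chi'|\le\epsilon$. Since $G+k\le1+a^2\theta^2$, estimate \eqref{vE} gives
\[
\cN(v)-\cN(\chi v)+\int(G+k)|\chi'|^2|v|^2\le(C\epsilon^2+o(1))\,\cE .
\]
On the support of $\chi$ we have $K\ge C_\epsilon^{-1}a$ for large $a$. There $W_0\le(1+o(1))W_1$ and $G+k\le o(1)W_2$. Applying \eqref{out} to $\chi v$, we conclude that
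\[
1.03\,\cN(v)\le(1+C\epsilon+o(1))\,\cE .
\]
Choose first $\epsilon$ small and then $a$ large. Now \eqref{S4b} gives $S\ge\cE/100>0$.
\end{proof}

For $|m|=1$ we cannot compute the index by letting $c\to\infty$. The next lemma supplies another path to the Laplacian.

\begin{lemma}\label{path}
For $0\le\tau\le1$, the operator $\ell^{-2\tau}\curl(\ell^{2\tau}\curl w)$ on solenoidal fields is nondegenerate in every mode $m\ne0$.
\end{lemma}

\begin{proof}
Let $s=\frac12+i\sigma$ and $n=s-1+2\tau$. The equations to be considered are
\[
k^{-\tau}\Div(k^\tau B)+(s-2)g=0,\qquad nB+k^{-\tau}J\nabla(k^\tau\zeta)=\nabla g .
\]
Take the curl of the second, use $\curl B=s\zeta$, and test with $\zeta$. The real part is
\[
\int|\nabla\zeta|^2+\big(\sigma^2+\tfrac14-\tau k^{-1}\big)|\zeta|^2=0,
\]
so $\zeta=0$ by \eqref{sector}. Then $nB=\nabla g$. Multiplying the first equation by $n$ and testing with $g$, we get
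\[
\int|\nabla g|^2+\big(\sigma^2-\tfrac34+2\tau+\tau k^{-1}\big)|g|^2=0,
\]
so $g=0$. Now $\Div(k^\tau B)=\curl B=0$, which gives $B=0$. Finally $\Delta h+s(s+1)h=0$, so $h=0$ and $v=0$.
\end{proof}

\section{Proofs of the main results}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\kappa_0$ be the force corresponding to $a=a_0$. By Theorem \ref{axi}, Lemma \ref{right} and Theorem \ref{left}, Proposition \ref{crit} applies in all the modes under consideration. Lemma \ref{fred} then gives the claim about $\dot H^1_\sigma$.

\emph{Step 1: The index.} In the modes $m\ne\pm1$, we join $L$ to $-\Delta$ by letting $c\to\infty$. In the modes $\pm1$, we first decrease $\tau$ from $1$ to $0$ in \eqref{Ltau}, and then do the same in Lemma \ref{path}. Both paths are continuous in the operator norm and consist of nondegenerate operators. The index of semi-Fredholm operators is locally constant \cite[Theorem IV.5.17]{Ka}. By Lemma \ref{fred}, $L+\lambda$ is therefore Fredholm of index zero for all $\lambda\notin(-\infty,0]$.

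\emph{Step 2: Invertibility.} By Proposition \ref{crit}, $L+1$ is injective, and hence invertible. By the analytic Fredholm theorem, the values $\lambda\notin(-\infty,0]$ for which $L+\lambda$ is not invertible form a discrete set. Since $V$ is homogeneous, this set is invariant under multiplication by positive numbers. So it is empty, which proves (i).

\emph{Step 3: The semigroup.} Fix $\vartheta\in(\frac\pi2,\pi)$. The inverses $(L+\lambda)^{-1}$ are uniformly bounded on the arc $|\lambda|=1$, $|\arg\lambda|\le\vartheta$. By scaling, the solution of $(L+\lambda)w=\PP(f+\Div\FF)$ satisfies
\begin{equation}\label{res}
|\lambda|\,\|w\|_{L^2}+|\lambda|^{1/2}\|\nabla w\|_{L^2}\le C\big(\|f\|_{L^2}+|\lambda|^{1/2}\|\FF\|_{L^2}\big)
\end{equation}
in the whole sector $|\arg\lambda|\le\vartheta$. Thus $-L$ generates a bounded analytic semigroup on $L^2_\sigma$. The Dunford integral, \eqref{res} and the Sobolev inequality give \eqref{semi}.
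\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1: The integral equation.} We look for $u(x,t)=(V+w)(x-\gamma(t),t)$. Then \eqref{SNS} is equivalent to
\[
\partial_tw+Lw+\PP\Div(w\otimes w)=\gamma'\cdot\nabla(V+w),\qquad w(0)=w_0 .
\]
Write $w=w^0+\omega$, where $w^0(x,t)=(e^{t\Delta}w_0)(x+\gamma(t))$. Let $\chi_t(x)=\chi(x/\sqrt t)$, where $\chi\in C_{\rm c}^\infty(\RR^3)$ is radial and equals $1$ near the origin. We have to solve
\begin{equation}\label{duh}
\omega(t)=\int_0^te^{-(t-t')L}\PP(f+\Div\FF)(t')\,dt',
\end{equation}
where
\[
f=\gamma'\cdot\nabla\big((1-\chi_t)V\big),\qquad\FF=\gamma'\otimes(\chi_tV+\omega)-V\otimes w^0-w^0\otimes V-w\otimes w .
\]
In the symmetric case, all these fields contain only modes in $N\mathbb Z$. So Theorem \ref{T2} applies in both cases.

\emph{Step 2: Existence.} We use Kato's iteration \cite{Ka2} in the norm
\[
[\omega]=\sup_{0<t<T}\big(t^{-1/4}\|\omega(t)\|_{L^2}+t^{1/8}\|\omega(t)\|_{L^4}\big).
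\]
The heat semigroup satisfies $t^{1/8}\|w^0\|_{L^4}+t^{1/2}\|w^0\|_{L^\infty}\le C\delta$. Splitting the integral at $|x|=\sqrt t$, we get $\|V\otimes w^0\|_{L^2}\le C\delta t^{-1/4}$. Hence, for $\delta\le1$,
\[
t^{3/4}\|f\|_{L^2}+t^{1/4}\|\FF\|_{L^2}\le C\big(\delta+\delta[\omega]+[\omega]^2\big).
\]
By \eqref{semi}, for $2\le q<6$ the $L^q$-norm of the right-hand side of \eqref{duh} is at most
\[
C_q\,t^{-\frac12+\frac3{2q}}\big(\delta+\delta[\omega]+[\omega]^2\big).
\]
Differences are estimated in the same way. For small $\delta$, the contraction principle gives a solution with $[\omega]\le C\delta$. The same bound yields (i), and also $\|\omega(t)\|_{L^3}\le C\delta$.

\emph{Step 3: Regularity.} For finite $T'\le T$ we have $\FF\in L^2(0,T';L^2)$. By \eqref{res} and the Plancherel theorem in time, its contribution to \eqref{duh} lies in $L^2(0,T';H^1)$. The contribution of $f$ has gradient $O(t^{-1/4})$ in $L^2$. Thus $\omega\in L^2(0,T';H^1)$ solves its equation weakly, and $u$ solves \eqref{SNS} with a suitable pressure. Away from the curve, $u$ is locally in $L^2_tH^1_x\cap L^\infty_tL^4_x$. Serrin's criterion \cite{Se} gives (ii).

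\emph{Step 4: Decay.} Let $\gamma=0$, $T=\infty$ and $w_0\in L^3$. The uniform bound in $L^3$ follows from Step 2. By the density of test functions in $L^3$,
\[
\|w^0\|_{L^3}+t^{1/8}\|w^0\|_{L^4}+t^{1/4}\|V\otimes w^0\|_{L^2}\to0\qquad\text{as }t\to\infty .
\]
Put $\Lambda=\limsup_{t\to\infty}t^{1/8}\|\omega(t)\|_{L^4}$. Rescale the integral in \eqref{duh} to $(0,1)$ and apply \eqref{semi} and Fatou's lemma. This gives $\Lambda\le C\delta\Lambda$, so $\Lambda=0$ for small $\delta$. Then $t^{1/4}\|\FF(t)\|_{L^2}\to0$, and the same argument with $q=3$ gives $\|\omega(t)\|_{L^3}\to0$. This proves (iii), and with it Theorem \ref{T1}.
\end{proof}

\end{document}
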